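\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ep}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}

\title{\bf\Large Finite dimensionality of solutions of polynomial growth
via coupling under a backward super Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
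On a complete weighted manifold with nonnegative Bakry--\'Emery Ricci
curvature, the harmonic functions of a given polynomial growth rate are shown
to form a finite dimensional space. No condition is imposed on the weight.
This follows from a bound $C(m)\exp(13\sqrt{md})$ for the dimension of the
space of solutions of degree $d$ to the heat equation along any complete
$m$-dimensional ancient super Ricci flow. In that generality the order
$\sqrt{md}$ of the exponent is optimal as $d\to\infty$. For ancient Ricci
flows with curvature bounded on compact time intervals we obtain the Euclidean
order $d^m$. Volume doubling is replaced by an inequality for mutual
information, which rests on the gradient estimates given by coupling.
\end{abstract}

\section{Introduction}

Yau conjectured that, on a complete manifold with nonnegative Ricci curvature,
the harmonic functions growing at most like a fixed power of the distance span
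a finite dimensional space. Colding and Minicozzi \cite{CM97} proved this. The
optimal order of the dimension was found in \cite{CM98,Li}, and the theory was
extended to ancient solutions of the heat equation in \cite{LZ,CM21}. These
proofs use volume doubling together with a Poincar\'e or mean value
inequality.

It is natural to ask the same question for the weighted Laplacian
$\Delta_V=\Delta-\langle\nabla V,\nabla\,\cdot\,\rangle$ under the condition
$\Ric+\Hess V\ge0$. Munteanu and Wang \cite{MW} gave an affirmative answer
when $V$ is bounded. For general $V$, Brighton \cite{Br} showed that bounded
$\Delta_V$-harmonic functions are constant. However, volume doubling already
fails for a linear function $V$ on $\R^m$, and to our knowledge finite
dimensionality has remained open for general $V$. The purpose of this paper is
to settle this problem and its counterpart for time-dependent metrics. We put
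\[
 A_m:=20\,\bigl(\e(m+1)\bigr)^{2m}.
\]
In the time-independent case our result reads as follows.

\begin{thm}\label{th:main}
Let $(M,g)$ be a complete connected Riemannian manifold of dimension $m$, let
$o\in M$, and let $V\in C^\infty(M)$ satisfy $\Ric+\Hess V\ge0$. For $d\ge1$,
let $\sH_d$ be the space of smooth $v$ with $\Delta_Vv=0$ and
$|v|\le C_v(1+d_g(o,\cdot))^d$ for some constant $C_v$. Then
\[
 \dim\sH_d\le A_m\exp\bigl(19\sqrt{md}\,\bigr).
\]
The same bound holds for the space of smooth solutions to
$\partial_sv=\Delta_Vv$ on $(-\infty,0]\times M$ with
$|v(s,x)|\le C_v(1+|s|+d_g(o,x))^d$.
\end{thm}

The general statement is Theorem \ref{th:general}. It concerns an arbitrary
complete ancient super Ricci flow with drift, and assumes neither a curvature
bound nor non-collapsing. Earlier results in this direction include the
Liouville theorems of Kunikawa and Sakurai \cite{KS} for ancient super Ricci
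flows, and the dimension bound of Colding and Minicozzi \cite{CM20} for ancient
mean curvature flows, which depends on the entropy of the flow. In contrast
with the classical case, our bound is not polynomial in $d$.
Theorem \ref{th:sharp} shows that this cannot be avoided in Theorem
\ref{th:general}: the dimension can be as large as
$c(m)\exp\sqrt{(m-1)d}$. For ancient Ricci flows whose curvature is bounded on
compact time intervals, we recover the optimal polynomial bound $C(m)d^m$, with
a constant depending on nothing but $m$ (Theorem \ref{th:RF}).

Our starting point is the work of Kuwada \cite{K}. Under a backward super Ricci
flow, the time derivative of the distance and the drift are compensated by the
Ricci term in the second variation of arclength. Kuwada turned this
cancellation into couplings by reflection and by parallel transport, using
geodesic random walks to pass through the cut locus. The resulting gradient
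estimates need no control of the geometry at infinity. They are the only global
geometric input to Theorem \ref{th:general}, where they allow us to integrate
Bochner's formula along the diffusion $X$.

Let us describe the argument informally. Suppose that there are $k$ independent
solutions of degree $d$, and collect them in a vector $U$. Then $U(t,X_t)$ is a
martingale. Because it grows polynomially, it changes little on some interval
$[t,b]$ with $b-t$ of order $t/d$. After a change of measure, the direction of
$U(t,X_t)$ is spread over about $k$ dimensions, and yet it can be read off from
$X_b$. Hence $X_b$ carries an amount of order $\log k$ of information about
$X_t$. On the other hand, this information is the time integral of a
difference of Fisher informations. That difference can be written in terms of
Laplacians of logarithms, and the drift cancels from it. Since
$(\Delta\varphi)^2\le m\|\Hess\varphi\|^2$, Bochner's formula then bounds the
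information by a multiple of $\sqrt{md}$.

Several ingredients are borrowed. The choice of a scale by Gram determinants
comes from \cite{CM97,Li}. Entropy was used to count harmonic functions of
linear growth on random graphs in \cite{BDKY}. The differential identities and
the reverse Poincar\'e inequality in Section \ref{sec:pre} belong to the
Bakry--\'Emery calculus \cite{BGL}, and the lower bound for the information is
a form of Fano's inequality. The new ingredients are Proposition
\ref{prop:info} and its combination with Proposition \ref{prop:scale}.

The paper is arranged as follows. Section \ref{sec:pre} draws the consequences
of the couplings that we need. Section \ref{sec:dim} contains the general
dimension bound. In Section \ref{sec:app} we deduce Theorem \ref{th:main},
prove the optimality of the exponent, and treat Ricci flows.

\section{Properties of the transition operators}\label{sec:pre}

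Let $M$ be a connected $m$-dimensional manifold without boundary. Let
$(g(t))_{t\ge0}$ be complete Riemannian metrics and $(Z(t))_{t\ge0}$ vector
fields on $M$, both smooth on $[0,\infty)\times M$. Gradients, Hessians and
norms at time $t$ are taken with respect to $g(t)$. Let $(\nabla Z)^\flat$ be
the symmetric tensor with $(\nabla Z)^\flat(v,v)=\langle\nabla_vZ,v\rangle$.
Throughout this section and the next we assume
\begin{equation}\label{eq:super}
 \partial_tg(t)+2(\nabla Z(t))^\flat\le\Ric_{g(t)}.
\end{equation}
When $Z=0$, this says that $s\mapsto g(-2s)$ is an ancient super Ricci flow.

Set $\sL_t=\frac12\Delta_{g(t)}+Z(t)$ and $D=\partial_t+\sL_t$. Let $X$ be the
$\sL_t$-diffusion and $\P_{s,x}$ its law given $X_s=x$. We write
$P_{s,t}\varphi(x)=\E_{s,x}[\varphi(X_t)]$. We fix $o\in M$, put
$\P=\P_{0,o}$, and denote by $\nu_t$ the law of $X_t$ under $\P$.

\begin{thm}[{\cite[Remark 3.3, Theorems 4.1 and 4.6, Corollary 4.3]{K}}]
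\label{th:K}
The diffusion $X$ does not explode, and the following hold for $0\le s<t$.
\begin{enumerate}
\item[(i)] For every Borel function $\varphi\colon M\to[0,1]$ and all
$x,y\in M$,
\[
 |P_{s,t}\varphi(x)-P_{s,t}\varphi(y)|\le
 \frac{d_{g(s)}(x,y)}{\sqrt{2\pi(t-s)}}.
\]
\item[(ii)] If $\varphi$ is bounded and $L$-Lipschitz for $g(t)$, then
$P_{s,t}\varphi$ is $L$-Lipschitz for $g(s)$.
\end{enumerate}
\end{thm}

Here (i) comes from the coupling by reflection and (ii) from the coupling by
parallel transport. We also use some standard facts of local parabolic theory.
For bounded Borel $\varphi$, the function $h(s,x)=P_{s,t}\varphi(x)$ is smooth
on $[0,t)\times M$ and solves $Dh=0$. It is smooth up to $s=t$ if $\varphi$ is
smooth. For $t>0$ the measure $\nu_t$ has full support.

If $Dh=0$, then Bochner's formula gives
\[
 D|\nabla h|^2=\|\Hess h\|^2+
 \bigl(\Ric-\partial_tg-2(\nabla Z)^\flat\bigr)(\nabla h,\nabla h).
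\]
Together with \eqref{eq:super} and the chain rule, this yields
\begin{equation}\label{eq:B1}
 D(h^2)=|\nabla h|^2,\qquad D|\nabla h|^2\ge0,
\end{equation}
and, when $h>0$,
\begin{equation}\label{eq:B2}
 D(h\log h)=\frac{|\nabla h|^2}{2h},\qquad
 D\frac{|\nabla h|^2}{h}\ge h\|\Hess\log h\|^2\ge\frac hm(\Delta\log h)^2.
\end{equation}
We integrate these relations as follows. Let $w$ be smooth and bounded on
$[s,t]\times M$, and suppose that $Dw$ is either bounded or nonnegative. Then
\begin{equation}\label{eq:Ito}
 \E_{s,x}[w(t,X_t)]-w(s,x)=\E_{s,x}\int_s^tDw(r,X_r)\,dr .
\end{equation}
To see this, apply It\^o's formula up to the exit times from an exhaustion of
$M$, and use non-explosion with bounded or monotone convergence. Theorem
\ref{th:K} will supply the boundedness of $w$.

For a smooth function $f\ge0$ on $M$, define the Fisher information
\[
 \cF_t(f):=\int_M\frac{|\nabla f|^2}{f}\,d\nu_t .
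\]
The quotient is set to $0$ where $f=0$; note that $\nabla f=0$ there.

\begin{lem}\label{lem:kernel}
Let $t<b$, let $E_1,\dots,E_N$ be a Borel partition of $M$, and put
$\pi_j=P_{t,b}1_{E_j}$. Then $\sum_j|\nabla\pi_j|^2/\pi_j\le m/(b-t)$.
\end{lem}

\begin{proof}
Let $\varphi$ be bounded and Borel, and set $h(s,\cdot)=P_{s,b}\varphi$. For
$b'\in(t,b)$, Theorem \ref{th:K}(i) shows that $|\nabla h|$ is bounded on
$[t,b']\times M$. By \eqref{eq:B1}, \eqref{eq:Ito} and Jensen's inequality,
\[
 (b'-t)|\nabla h|^2(t,x)\le\E_{t,x}\int_t^{b'}|\nabla h|^2(r,X_r)\,dr
 \le P_{t,b}(\varphi^2)(x).
\]
Let $b'\uparrow b$. Fix a unit vector $v\in T_xM$ and choose
$\varphi=\sum_j(v\pi_j/\pi_j(x))1_{E_j}$, omitting the terms with
$\pi_j(x)=0$. Then both $v(P_{t,b}\varphi)$ and $P_{t,b}(\varphi^2)(x)$ equal
$S:=\sum_j(v\pi_j)^2/\pi_j(x)$. Hence $(b-t)S^2\le S$, so $S\le1/(b-t)$. It
remains to sum over an orthonormal basis of $T_xM$.
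\end{proof}

\begin{lem}\label{lem:transport}
Let $t>0$, and let $f\in C_c^\infty(M)$ satisfy $f\ge0$ and
$\int f\,d\nu_t=1$. If $\varphi\ge0$ is $1$-Lipschitz for $g(t)$, then
\[
 \int\varphi f\,d\nu_t\le\int\varphi\,d\nu_t+t\,\cF_t(f)^{1/2}.
\]
\end{lem}

\begin{proof}
By approximation we may take $\varphi$ smooth and bounded. For $\eta\in(0,1)$,
set $h(s,\cdot)=P_{s,t}((1-\eta)f+\eta)$ and $w(s,\cdot)=P_{s,t}\varphi$. By
Theorem \ref{th:K}(ii), $|\nabla h|$ is bounded and $|\nabla w|\le1$. We have
$\int h\,d\nu_s=1$. By \eqref{eq:B2} and \eqref{eq:Ito}, $\cF_s(h(s,\cdot))$ is
nondecreasing in $s$, and so it is at most $\cF_t(f)$. The Cauchy--Schwarz
inequality now gives $\int|\nabla h|\,d\nu_s\le\cF_t(f)^{1/2}$. Apply
\eqref{eq:Ito} to $hw$, for which $D(hw)=\langle\nabla h,\nabla w\rangle$, and
let $\eta\downarrow0$.
\end{proof}

\section{Dimension bound via mutual information}\label{sec:dim}

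For $d\ge1$, let $\sP_d$ be the space of smooth functions $u$ on
$[0,\infty)\times M$ such that $Du=0$ and, for some constant $C_u$,
\[
 \E\Bigl[\sup_{0\le s\le t}u(s,X_s)^2\Bigr]\le C_u(1+t)^d
 \qquad\text{for all }t\ge0 .
\]
For such $u$ the process $u(t,X_t)$ is a square integrable martingale. On
$\R^m$ with $Z=0$, the space $\sP_d$ contains all polynomial solutions of
parabolic degree at most $d$. This section is devoted to the following result.

\begin{thm}\label{th:general}
Under \eqref{eq:super}, for every $d\ge1$,
\[
 \dim\sP_d\le A_m\exp\bigl(13\sqrt{md}\,\bigr).
\]
\end{thm}

We split the proof into two propositions. The first says that a large space of
solutions makes $X_b$ a good predictor of $X_t$ under a suitable change of
measure.

\begin{prop}\label{prop:scale}
Suppose that $\sP_d$ contains a subspace of dimension $k\ge1$. Then there are
times $0<t<b$, a number $\ep>0$, a function $0\le f\in C_c^\infty(M)$ with
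$\int f\,d\nu_t=1$, a Borel partition $E_1,\dots,E_N$ of $M$, and Borel sets
$B_1,\dots,B_N\subset M$ with the following properties.
\begin{enumerate}
\item[(i)] $\ep\le b-t\le2\ep$, \ $40d\ep\le t\le41d\ep$, \ and
$\cF_t(f)\le1/(2\ep)$.
\item[(ii)] $\int_{B_j}f\,d\nu_t\le5/k$ for every $j$.
\item[(iii)] Let $\Q=f(X_t)\,\P$, and let $J$ be the index for which
$X_b\in E_J$. Then $\Q[X_t\in B_J]\ge1/2$.
\end{enumerate}
\end{prop}

The second limits the information that any such predictor can carry.

\begin{prop}\label{prop:info}
Let $t,\ep>0$ and $0\le f_1,\dots,f_N\in C_c^\infty(M)$. Put $f=\sum_jf_j$ and
$z_j=\int f_j\,d\nu_t$. Suppose that
\[
 \sum_jz_j=1,\qquad\cF_t(f)\le\frac1{2\ep},\qquad
 \sum_j\cF_t(f_j)\le\frac{m+1/2}{\ep}.
\]
Then
\begin{equation}\label{eq:info}
 I:=\sum_j\int f_j\log\frac{f_j}{z_jf}\,d\nu_t
 \le\sqrt{\frac{mt}{\ep}}+m\log\bigl(\e(m+1)\bigr).
\end{equation}
\end{prop}

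\begin{proof}[Proof of Theorem \ref{th:general}]
Take a $k$-dimensional subspace of $\sP_d$ and apply Proposition
\ref{prop:scale}. Put $\pi_j=P_{t,b}1_{E_j}$ and $f_j=f\pi_j$. Since
$\sum_j\pi_j=1$ and $\sum_j\nabla\pi_j=0$, Lemma \ref{lem:kernel} gives
\[
 \sum_j\cF_t(f_j)=\cF_t(f)+\int f\sum_j\frac{|\nabla\pi_j|^2}{\pi_j}\,d\nu_t
 \le\frac{m+1/2}{\ep}.
\]
Proposition \ref{prop:info} therefore yields
$I\le\sqrt{41md}+m\log(\e(m+1))$.

By the Markov property, the law of $(X_t,J)$ under $\Q$ is
$f_j(x)\nu_t(dx)$. The product of its marginals is $z_jf(x)\nu_t(dx)$, and $I$
is the relative entropy of the former with respect to the latter. Let $\alpha$
and $\beta$ be the masses that these two measures give to
$\{(x,j)\mid x\in B_j\}$. By (iii) and (ii), $\alpha\ge1/2$ and $\beta\le5/k$.
Jensen's inequality on this set and on its complement gives
\[
 I\ge\alpha\log\frac\alpha\beta+(1-\alpha)\log\frac{1-\alpha}{1-\beta}
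 \ge\alpha\log\frac1\beta-\log2\ge\frac12\log\frac k5-\log2 .
\]
Thus $k\le20\,\e^{2I}$. Since $2\sqrt{41}<13$, the theorem follows.
\end{proof}

\subsection{Choice of a scale}

\begin{proof}[Proof of Proposition \ref{prop:scale}]
On the given $k$-dimensional subspace, consider the quadratic forms
$G_s(u)=\E[u(s,X_s)^2]$. They are nondecreasing in $s$ by the martingale
property. Since $\nu_s$ has full support for $s>0$, no $u\ne0$ lies in the
kernel of every $G_s$. Hence $G_s$ is positive definite for large $s$. In a
fixed basis, Hadamard's inequality gives $\det G_s\le C(1+s)^{kd}$.

Set $\delta=1/(20d)$. As $\e^\delta>1+\delta$, there is an integer $i$ such
that, for $a=(1+\delta)^i$ and $b=(1+\delta)a$, the form $G_a$ is positive
definite and
\[
 \det G_b\le\e^{kd\delta}\det G_a=\e^{k/20}\det G_a .
\]
All eigenvalues of $G_b$ relative to $G_a$ are at least $1$. So at least $k/2$
of them are at most $\e^{1/10}<10/9$. Let $u_1,\dots,u_\ell$, with
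$\ell\ge k/2$, be corresponding $G_a$-orthonormal eigenvectors, and put
$U=(u_1,\dots,u_\ell)$. Then
\begin{equation}\label{eq:gram}
 1\le\E\bigl[\langle U(s,X_s),e\rangle^2\bigr]\le\frac{10}9
 \qquad\text{for }s\in[a,b]\text{ and unit vectors }e\in\R^\ell .
\end{equation}
It follows that
\[
 \int_a^b\E\bigl[|\nabla U|^2(s,X_s)\bigr]ds
 =\E\bigl[|U(b,X_b)|^2-|U(a,X_a)|^2\bigr]\le\frac\ell9 .
\]
Put $\ep=(b-a)/2=a/(40d)$, and choose $t\in[a,a+\ep]$ with
$\E[|\nabla U|^2(t,X_t)]\le\ell/(9\ep)$. The first two claims in (i) then
hold.

Since $g(t)$ is complete, there are functions $\chi\in C_c^\infty(M;[0,1])$
tending to $1$ pointwise with $\sup|\nabla\chi|\to0$. For such a $\chi$ set
\[
 z=\int\chi^2|U(t,\cdot)|^2d\nu_t,\qquad f=z^{-1}\chi^2|U(t,\cdot)|^2 .
\]
Then $\cF_t(f)\le4z^{-1}\int|\nabla(\chi U)|^2d\nu_t$. In the limit, $z$ is at
least $\ell$ and this upper bound is at most $4/(9\ep)$. We can therefore fix
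$\chi$ so that $z\ge8\ell/9$ and $\cF_t(f)\le1/(2\ep)$. This completes (i).

Choose unit vectors $e_1,\dots,e_N\in\R^\ell$ and a Borel partition
$E_1,\dots,E_N$ of $M$ such that the angle between $U(b,y)$ and $e_j$ is at
most $\pi/12$ whenever $y\in E_j$ and $U(b,y)\neq0$. Define
\[
 B_j=\bigl\{x\in M\bigm||U(t,x)|^2\le2\langle U(t,x),e_j\rangle^2\bigr\}.
\]
By \eqref{eq:gram},
\[
 \int_{B_j}f\,d\nu_t\le\frac2z\cdot\frac{10}9\le\frac5{2\ell}\le\frac5k ,
\]
which is (ii).

Finally, put $\xi=U(t,X_t)$ and $\zeta=U(b,X_b)$. The martingale property and
\eqref{eq:gram} give $\E|\zeta-\xi|^2\le\ell/9$. Hence
\[
 \Q\bigl[|\zeta-\xi|>|\xi|/2\bigr]
 \le\frac1z\E\bigl[|\xi|^2;\ |\xi|<2|\zeta-\xi|\bigr]
 \le\frac4z\cdot\frac\ell9\le\frac12 .
\]
Under $\Q$ we have $\xi\ne0$ almost surely. If $|\zeta-\xi|\le|\xi|/2$, then
$\zeta\neq0$ and the angle between $\xi$ and $\zeta$ is at most $\pi/6$. The
angle between $\xi$ and $e_J$ is then at most $\pi/4$, so $X_t\in B_J$. This
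proves (iii).
\end{proof}

\subsection{Upper bound for the information}

\begin{proof}[Proof of Proposition \ref{prop:info}]
Replace each $f_j$ by $(1-\eta)f_j+\eta/N$, where $\eta\in(0,1)$. This
preserves the three numerical hypotheses, and the new value of $I$ tends to the
old one as $\eta\downarrow0$. We may thus suppose instead that each $f_j$ is
smooth, positive, and constant outside a compact set.

Put $h_j(s,\cdot)=P_{s,t}f_j$ and $h=\sum_jh_j$. On $[0,t]\times M$ these
functions are smooth and lie between positive constants. Their gradients are
bounded by Theorem \ref{th:K}(ii). We have $h_j(0,o)=z_j$ and
$\int h\,d\nu_s=1$. Define
\[
 F(s)=\cF_s(h(s,\cdot)),\quad S(s)=\sum_j\cF_s(h_j(s,\cdot)),\quad
 \Theta=S-F,\quad\Phi=S+F .
\]
These functions are continuous on $[0,t]$ by bounded convergence. By
\eqref{eq:B2} and \eqref{eq:Ito}, $F$ and $S$ are nondecreasing and
\begin{equation}\label{eq:I}
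 I=\frac12\int_0^t\Theta(s)\,ds .
\end{equation}

The main observation is the pointwise identity
\begin{equation}\label{eq:key}
 \sum_j\frac{|\nabla h_j|^2}{h_j}-\frac{|\nabla h|^2}h
 =h\,\Delta\log h-\sum_jh_j\,\Delta\log h_j .
\end{equation}
It follows from $h\Delta\log h=\Delta h-|\nabla h|^2/h$ and
$\Delta h=\sum_j\Delta h_j$. Here $\Delta$ is the Laplacian without drift.
Integrate \eqref{eq:key} against $\nu_s$ and apply the Cauchy--Schwarz
inequality with the weights $h,h_1,\dots,h_N$, whose total mass is $2$. We get
\[
 \Theta(s)^2\le2\int\Bigl(h(\Delta\log h)^2+
 \sum_jh_j(\Delta\log h_j)^2\Bigr)d\nu_s .
\]
By \eqref{eq:B2} and \eqref{eq:Ito} once more,
\begin{equation}\label{eq:Riccati}
 \Phi(s')-\Phi(s)\ge\frac1{2m}\int_s^{s'}\Theta(r)^2dr
 \qquad(0\le s\le s'\le t).
\end{equation}

Put $y=\Phi-1/\ep$. Since $F\le1/(2\ep)$ on $[0,t]$, we have $\Theta\ge y$.
Also $y(t)\le m/\ep$. If $y(s)>0$, then $y>0$ on $[s,t]$, and
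\eqref{eq:Riccati} shows that the lower right derivative of $-1/y$ is at least
$1/(2m)$ on $[s,t)$. Thus $1/y(s)\ge\ep/m+(t-s)/(2m)$. In every case,
\begin{equation}\label{eq:Phi}
 \Theta(s)\le\Phi(s)\le\frac1\ep+\frac{2m}{t-s+2\ep}.
\end{equation}
Let $s_0=\max\{t-2m\ep,0\}$. By \eqref{eq:Phi},
\[
 \int_{s_0}^t\Theta\,ds\le2m+2m\log(m+1).
\]
If $s_0>0$, then \eqref{eq:Phi} gives $\Phi(s_0)\le2/\ep$, and
\eqref{eq:Riccati} yields
\[
 \int_0^{s_0}\Theta\,ds\le\Bigl(t\int_0^{s_0}\Theta^2ds\Bigr)^{1/2}
 \le\bigl(2mt\,\Phi(s_0)\bigr)^{1/2}\le2\sqrt{\frac{mt}\ep}.
\]
Substituting these two bounds in \eqref{eq:I} proves \eqref{eq:info}.
\end{proof}

\section{Weighted manifolds and Ricci flows}\label{sec:app}

\begin{proof}[Proof of Theorem \ref{th:main}]
Take $g(t)=g$ and $Z=-\frac12\nabla V$. Then $\sL_t=\frac12\Delta_V$, and
\eqref{eq:super} is the condition $\Ric+\Hess V\ge0$. Let $r=d_g(o,\cdot)$.
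Along a minimal geodesic from $o$, before its cut point,
\[
 \partial_r(\Delta_Vr)=-\|\Hess r\|^2-(\Ric+\Hess V)(\nabla r,\nabla r)\le0 .
\]
Moreover $r^2$ is smooth near $o$. Hence $\rho=(1+r^2)^{1/2}$ satisfies
$\Delta_V\rho\le C$ off the cut locus of $o$.

In Kendall's It\^o formula for the radial process, the cut locus contributes a
nonincreasing term. (See \cite[Theorem 3.5.1]{Hsu}; the drift is added by
Girsanov's theorem up to exit times from compact sets.) Therefore
$\rho(X_t)\le1+Ct+N_t$, where $N$ is a continuous martingale with $N_0=0$ and
$\langle N\rangle_t\le t$. By the Burkholder--Davis--Gundy inequality,
\[
 \E\Bigl[\sup_{s\le t}\rho(X_s)^{2d}\Bigr]\le C'(1+t)^{2d}.
\]
So if $v$ is an ancient solution as in the theorem, then $u(t,x)=v(-t/2,x)$
belongs to $\sP_{2d}$. The elements of $\sH_d$ are the time-independent
solutions of this kind. Theorem \ref{th:general} and $13\sqrt2<19$ finish the
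proof.
\end{proof}

We next show that the exponent in Theorem \ref{th:general} has the right order.
The argument also bounds the spectrum of a positively curved weighted manifold
in terms of its dimension alone. See \cite{Mi} for related comparison problems.

\begin{thm}\label{th:sharp}
Let $(M,g_0)$ be complete, connected and $m$-dimensional, with
$\Ric+\Hess V\ge g_0$. Let $n(\lambda)$ be the number of eigenvalues of
$-\Delta_V$ on $L^2(\e^{-V}\vol)$ not exceeding $\lambda$, counted with
multiplicity.
\begin{enumerate}
\item[(i)] The pair $g(t)=(1+t)g_0$, $Z(t)=-\frac12\nabla^{g(t)}V$ satisfies
\eqref{eq:super}. For this pair and every $d\ge1$,
\[
 n(d)\le\dim\sP_d\le A_m\exp\bigl(13\sqrt{md}\,\bigr).
\]
\item[(ii)] For each $m\ge2$ there are such a triple $(M,g_0,V)$ and a constant
$c(m)>0$ with $n(d)\ge c(m)\exp\sqrt{(m-1)d}$ for all $d\ge1$.
\end{enumerate}
\end{thm}

\begin{proof}
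(i) We have $\partial_tg=g_0$, $2(\nabla Z)^\flat=-\Hess V$ and
$\Ric_{g(t)}=\Ric_{g_0}$, so \eqref{eq:super} holds. Also
$\sL_t=\Delta_V/(2(1+t))$. Thus $X_t=Y_\tau$ with $\tau=\frac12\log(1+t)$,
where $Y$ is the $\Delta_V$-diffusion.

Let $\psi$ be an eigenfunction with eigenvalue $\lambda\le d$, and put
$u=(1+t)^{\lambda/2}\psi$. Then $Du=0$, and
$u(t,X_t)=\e^{\lambda\tau}\psi(Y_\tau)$ is a martingale. Under our curvature
assumption $\e^{-V}\vol$ is finite and the semigroup is hypercontractive
\cite[Chapter 5]{BGL}, so $\psi\in L^4$. Let $p_\tau$ be the symmetric heat
kernel of $\Delta_V$. For $\tau\ge1$,
\[
 \E[\psi(Y_\tau)^2]\le\|p_\tau(o,\cdot)\|_2\|\psi\|_4^2
 \le p_2(o,o)^{1/2}\|\psi\|_4^2 .
\]
Doob's inequality now gives $u\in\sP_d$. Independent eigenfunctions give
independent solutions, and Theorem \ref{th:general} applies.

(ii) Let $(M,g_0)$ be the hyperbolic space with $\Ric=-g_0$, and let $V=r^2$
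with $r=d_{g_0}(o,\cdot)$. Then $\Hess V\ge2g_0$, so the assumption holds. The
operator $-\Delta_V$ is unitarily equivalent to $-\Delta+W$, where
$W=r^2-\frac12\Delta(r^2)$. Since $W\to\infty$ at infinity, the spectrum is
discrete. We also have $W\le r^2$.

For $R\ge2$, the ball of radius $R$ about $o$ contains at least
$c\,\e^{\sqrt{m-1}R}$ disjoint unit balls, as one sees by comparing volumes for
a maximal $2$-separated set. Let $\lambda_0$ be the first Dirichlet eigenvalue
of a unit ball. The min-max principle gives
$n(\lambda_0+R^2)\ge c\,\e^{\sqrt{m-1}R}$. As $n(d)\ge1$ for every $d\ge1$, the
claim follows.
\end{proof}

The growth in (ii) does not occur for the following class of Ricci flows.

\begin{thm}\label{th:RF}
Let $(g(t))_{t\ge0}$ be complete metrics on a connected $m$-manifold $M$ with
$\partial_tg(t)=\Ric_{g(t)}$, and let $Z=0$. Suppose that the curvature tensor
is bounded on $[0,T]\times M$ for each $T$. Then $\dim\sP_d\le C(m)\,d^m$ for
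every $d\ge1$.
\end{thm}

The order $d^m$ is attained on $\R^m$. For the proof, let $p(s,x;t,y)$ be the
transition density with respect to $\vol_{g(t)}$, and put
$\sigma(s,x;t)=-\E_{s,x}[\log p(s,x;t,X_t)]$. Up to normalization, $\sigma$ is
the pointed Nash entropy of the ancient Ricci flow $s\mapsto g(-2s)$. We quote
four facts.
\begin{enumerate}
\item[(a)] The scalar curvature is nonnegative \cite[Corollary 2.5]{Ch}.
Consequently $\int p(s,x;t,y)\,\vol_{g(s)}(dx)\le1$.
\item[(b)] The function $\sigma(s,x;t)-\frac m2\log(t-s)$ is nonincreasing in
$t$ \cite[Proposition 5.2]{Ba}; see also \cite{HN}.
\item[(c)] The variance of $\log p(s,x;t,X_t)$ under $\P_{s,x}$ is at most $m$
\cite[Proposition 5.13]{Ba}.
\item[(d)] For each $t>0$ there is $x_0\in M$ with
$\int d_{g(t)}(x_0,\cdot)^2d\nu_t\le H_mt$, where $H_m$ depends only on $m$
\cite[Proposition 3.12]{Ba}.
\end{enumerate}
These are stated in \cite{Ba} for compact $M$. Their validity under our
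curvature assumption is explained in the appendix of \cite{Ba2}.

\begin{proof}[Proof of Theorem \ref{th:RF}]
Take a $k$-dimensional subspace of $\sP_d$, and let $t,b,\ep,f,\Q,J$ and the
sets $E_j,B_j$ be given by Proposition \ref{prop:scale}. Choose $x_0$ as in
(d). By Lemma \ref{lem:transport} and Proposition \ref{prop:scale}(i),
\[
 \E_\Q[d_{g(t)}(x_0,X_t)]\le\sqrt{H_mt}+\frac t{\sqrt{2\ep}}
 \le\bigl(\sqrt{H_m}+5\bigr)\sqrt{td}.
\]
Fix $\Lambda=\Lambda(m)\ge1$ with
$2(\sqrt{H_m}+5)/\sqrt{2\pi\Lambda}\le1/100$, and put $c=t+\Lambda td$. Then
$c>b$ and $(c-t)/(b-t)\le41\Lambda d^2$. Define
\[
 q(y)=\int p(b,y;c,y')\,p(t,x_0;c,y')\,\vol_{g(c)}(dy').
\]
By (a), $\int q\,d\vol_{g(b)}\le1$.

We claim that each of the following inequalities fails with $\Q$-probability
at most $1/100$:
\begin{align*}
 \log p(t,X_t;b,X_b)&\le-\sigma(t,X_t;b)+10\sqrt m,\\
 \log p(t,X_t;c,X_c)&\ge-\sigma(t,X_t;c)-10\sqrt m,\\
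 p(t,X_t;c,X_c)&\le2\,p(t,x_0;c,X_c),\\
 p(t,x_0;c,X_c)&\le100\,q(X_b).
\end{align*}
Under $\Q$, the process after time $t$ is still the $\sL_t$-diffusion. The
first two cases therefore follow from (c) and Chebyshev's inequality. The last
follows from Markov's inequality, conditionally on $X_b$. For the third we use
the coupling by reflection. Given $X_t=x$, its failure probability is at most
\[
 2\int\bigl(p(t,x;c,\cdot)-p(t,x_0;c,\cdot)\bigr)_+\,d\vol_{g(c)}
 \le\frac{2\,d_{g(t)}(x,x_0)}{\sqrt{2\pi(c-t)}}
\]
by Theorem \ref{th:K}(i). The $\Q$-mean of the right hand side is at most
$1/100$ by the choice of $\Lambda$. This proves the claim.

When all four inequalities hold, (b) gives
\[
 p(t,X_t;b,X_b)\le K\,q(X_b),\qquad
 K:=200\,\e^{20\sqrt m}(41\Lambda d^2)^{m/2}.
\]
Combining this with Proposition \ref{prop:scale}(iii) and then (ii), we obtain
\begin{align*}
 \frac25&\le\Q\bigl[X_t\in B_J,\ p(t,X_t;b,X_b)\le Kq(X_b)\bigr]\\
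 &\le K\sum_j\int_{E_j}q\,d\vol_{g(b)}\int_{B_j}f\,d\nu_t\le\frac{5K}k .
\end{align*}
Hence $k\le13K=C(m)d^m$.
\end{proof}

\begin{cor}
On a complete steady gradient Ricci soliton $\Ric+\Hess V=0$ of dimension $m$
with bounded curvature, $\dim\sH_d\le C(m)d^m$ for all $d\ge1$.
\end{cor}

\begin{proof}
The sum of $|\nabla V|^2$ and the scalar curvature is constant on a steady
soliton, so $-\frac12\nabla V$ generates a global flow $\theta_t$. The metrics
$g(t)=\theta_t^*g$ satisfy the assumptions of Theorem \ref{th:RF}, and
$\theta_t(X_t)$ is the $\frac12\Delta_V$-diffusion. The moment bound in the
proof of Theorem \ref{th:main} shows that $v\mapsto v\circ\theta_t$ embeds
$\sH_d$ in $\sP_{2d}$.
\end{proof}

\begin{remark}
Two questions are not answered here. First, the example in Theorem
\ref{th:sharp} depends on time, and we do not determine the optimal order in
$d$ for the static Theorem \ref{th:main}. Second, the curvature assumption in
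Theorem \ref{th:RF} is used only for (a)--(d). Without it, Theorem
\ref{th:general} still gives finite dimensionality, but we have not proved the
bound $C(m)d^m$. Entropy estimates for complete Ricci flows without curvature
bounds have recently been obtained by Huang and Peng \cite{HP}.
\end{remark}

\end{document}
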